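# Singular minimizers of the thin one-phase problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimizers of the thin (fractional) one-phase functional can have singular free boundaries, for every order $s\in(0,1)$. We construct a non-flat minimizing cone over $\mathbb R^{14}$ for all $s$. For $s\le\frac12$, which includes the classical thin one-phase problem, we construct one over $\mathbb R^{12}$. Hence the critical dimension is finite and bounded uniformly in $s$. The proof uses no computer calculations.

## 1. Introduction

Fix $s\in(0,1)$ and write $X=(x,y)\in\mathbb R^n\times[0,\infty)$. For a ball $B\subset\mathbb R^{n+1}$ centred at the origin, the functional of Caffarelli, Roquejoffre and Sire [CRS] is
$$
J(u)=\int_{B\cap\{y>0\}}y^{1-2s}|\nabla u|^2\,dX+\Lambda\,\big|\{x:(x,0)\in B,\ u(x,0)>0\}\big| .
$$
It is the extension form of the Alt–Caffarelli functional for $(-\Delta)^s$.

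All functions below lie locally in the weighted space $H^1(y^{1-2s})$, up to $\{y=0\}$. A function $u\ge0$ is a *global minimizer* if $J(u)\le J(g)$ for every $B$ and every $g\ge0$ that equals $u$ near $\partial B$. A *minimizing cone* is a nonzero global minimizer that is homogeneous of degree $s$.

The flat cone is $H(x_n,y)$, where
$$
H(\xi,y)=\Big(\frac{\xi+\sqrt{\xi^2+y^2}}2\Big)^s .
$$
A constant multiple of $H$ is a global minimizer [EKPSS, Proposition 2.2]. Multiplying $u$ by a constant rescales $\Lambda$, so we fix $\Lambda$ such that **$H$ is a global minimizer for $n=1$**. This is the only result about $J$ that we use.

### Previous results

Let $k_s^*$ be the least $n$ for which a non-flat minimizing cone exists. The free boundary $\partial\{u(\cdot,0)>0\}$ of a minimizer is regular outside a set of dimension at most $n-k_s^*$ [DS, DSS, EKPSS]. The following was known.

* $k_s^*\ge3$. This is due to De Silva and Savin [DS] for $s=\frac12$, and to Engelstein, Kauranen, Prats, Sakellaris and Sire [EKPSS] for all $s$.
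* Axially symmetric stable cones are flat for $n\le5$, by Fernández-Real and Ros-Oton [FR].

The existence of a singular minimizer is recorded as unknown in [EKPSS, §1]. The question of the critical dimension is posed in [FR, §1] and [EFY, §1.3]. To our knowledge, no singular minimizer was known for any $n$ or $s$, so $k_s^*=\infty$ had not been excluded.

For the local Bernoulli problem, De Silva and Jerison [DJ] found a singular minimizer in $\mathbb R^7$. Further examples are in [FTW], and the preprint [O] shows that seven is optimal. For the fractional perimeter, singular minimizing cones were found very recently [NP, P, dPW]. These results concern different functionals.

### The result

**Theorem 1.** *Suppose that either $m\ge7$ and $0<s<1$, or $m=6$ and $0<s\le\frac12$. Let $n=2m$ and $x=(x',x'')\in\mathbb R^m\times\mathbb R^m$. Then there are $\epsilon\in(\frac12,2)$ and an $O(m)\times O(m)$-invariant minimizing cone $U$ with*
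$$
\{U(\cdot,0)>0\}=\{|x'|^2>\epsilon|x''|^2\}.
$$

By Fubini's theorem, a global minimizer remains one when dummy variables are added. This gives the following.

**Corollary.** *Let $n_0=12$ if $s\le\frac12$ and $n_0=14$ otherwise. Then $k_s^*\le n_0$. For every $n\ge n_0$ there is a global minimizer whose free boundary has a singular set of dimension $n-n_0$.*

We do not determine $k_s^*$. It is conjectured that $k_s^*\ge7$ [FR], and that $k_s^*\le8$ for $s\ge\frac12$ [EKPSS].

### Method

We start from the idea of Firester, Tsiamis and Zhao [FTZ] for the local problem. One takes the free boundary to be the cone over a leaf of an isoparametric foliation. The overdetermined condition then becomes a normalization, and an ODE selects the leaf.

In the thin problem the variable $y$ obstructs this reduction. We recover it for the Clifford foliation by continuing the leaves into $\{y>0\}$ as confocal quadric cones. These are the classical sphero-conal coordinates; see [V] for the weighted case. The hypergeometric equation of [FTZ] is replaced by a matched pair of Heun equations (§2). A monotonicity property of their solutions gives a one-sided Hessian estimate for $U$ (§3).

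As in [BDG, DJ], minimality comes from sub- and supersolutions on the two sides of the cone. Ours are explicit reparametrizations of $U$ that keep the free boundary condition exactly (§4). Their linearizations resemble Cabré's supersolution for the saddle solution of the Allen–Cahn equation [C]. We conclude by a direct energy comparison (§5).

## 2. A pair of Heun equations

Let $m\ge6$, $0<|\sigma|<1$ and $0<\alpha<1$. Put
$$
\beta=1-\alpha,\qquad \tau=m(\beta-\alpha),\qquad P(t)=(\alpha+t)(\beta-t).
$$
On $(0,\beta)$ consider
$$
tf''+\Big(1+\sigma+\frac{mtP'}{2P}\Big)f'+\frac{\sigma\,(h-(2m+\sigma)t)}{4P}\,f=0. \tag{2.1}
$$
Its self-adjoint form is
$$
(t^{1+\sigma}P^{m/2}f')'+\tfrac\sigma4\,(h-(2m+\sigma)t)\,t^\sigma P^{m/2-1}f=0 .
$$
Define $h=h(\sigma,\alpha)$ by requiring that $\sigma h/4$ be the lowest eigenvalue under the natural boundary conditions, $t^{1+\sigma}P^{m/2}f'\to0$ at both ends.

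After rescaling the interval to $(0,1)$, the weights in the Rayleigh quotient are Jacobi weights times smooth positive factors, and the potential is bounded. The factors and the potential depend continuously on $\alpha$. So the lowest eigenvalue is attained, is continuous in $\alpha$, and has a positive eigenfunction $f$.

The Frobenius exponents are $\{0,-\sigma\}$ at $0$ and $\{0,1-\frac m2\}$ at $\beta$. The boundary conditions select the exponent $0$ at each end. Thus $f$ is analytic and positive on $[0,\beta]$. We normalize $f(0)=1$.

**Lemma 2.** $\;2(1+\sigma)\beta<h<(m+\sigma)\beta$.

*Proof.* For $f_0=(\alpha+t)^{-\sigma/2}$, the left side of (2.1) equals
$$
\frac{\sigma f_0}{4P}\Big[h-2(1+\sigma)\beta-(m-2-\sigma)\frac t{\alpha+t}\Big].
$$
By Green's identity, the bracket has integral zero against the positive weight $ff_0t^\sigma P^{m/2-1}$. Since $0<t/(\alpha+t)<\beta$ on $(0,\beta)$, the claim follows. ∎

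Set
$$
W=1+\frac{2tf'}{\sigma f},\qquad A=h-\tau,\qquad a=A-\sigma\beta .
$$
Then (2.1) becomes
$$
2W'+\sigma\frac{W^2-1}t+\frac{mP'W+A-\sigma t}{P}=0,\qquad W(0)=1,\quad W(\beta)=\frac am. \tag{2.2}
$$

**Lemma 3.** *Suppose $a>0$. Then $(\alpha+t)W$ is positive and decreasing on $[0,\beta]$, and*
$$
a\,\big(h+2(1+\sigma)\alpha\big)\le2(1+\sigma)m\alpha. \tag{2.3}
$$

*Proof.* Rewrite (2.2) as
$$
2W'+\Big(\frac{\sigma W}t+\frac{mP'}P\Big)W=\frac1P\Big(\sigma\alpha\frac{\beta-t}t-a\Big).
$$
The right side is either negative throughout, or changes sign once, from positive to negative. So for a positive integrating factor $M$, the function $MW$ either decreases, or increases and then decreases. It is positive near both ends, and hence $W>0$.

We may therefore write $W=1/(1+t\kappa(t))$ with $\kappa$ analytic on $[0,\beta]$. By (2.1), (2.2) and Lemma 2,
$$
\kappa(0)=\frac h{2(1+\sigma)\alpha\beta}>\frac1\alpha,\qquad \kappa(\beta)=\frac{m-a}{a\beta}.
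$$
Equation (2.2) reads $2tP\kappa'=Q(t,\kappa)$, where
$$
Q(t,c)=(1+ct)\big[mP'+(A-\sigma t)(1+ct)\big]-cP\,(2+2\sigma+\sigma ct).
$$
The terms in $t^3$ cancel, so $Q(\cdot,c)$ is a polynomial of degree at most two. Moreover,
$$
Q(0,c)=2(1+\sigma)\alpha\beta\,(\kappa(0)-c),\qquad Q(\beta,c)=a\beta(1+c\beta)(c-\kappa(\beta)),
$$
and for $c>1/\alpha$,
$$
Q(-1/c,c)=-c(2+\sigma)P(-1/c)<0 .
$$

We claim that $\kappa$ is nondecreasing. If not, then since $\kappa(0)>1/\alpha$ there is $t_1\in(0,\beta)$ with $\kappa'(t_1)<0$ and $c:=\kappa(t_1)>1/\alpha$. Moving $t_1$ slightly, we may assume that $c$ is a regular value of $\kappa$, different from $\kappa(0)$ and $\kappa(\beta)$. We have $Q(t_1,c)<0$.

There is $t_0\in[0,t_1)$ with $Q(t_0,c)>0$. Indeed, if $\kappa(0)>c$ take $t_0=0$, and otherwise take a point where $\kappa$ crosses $c$ upwards. Likewise there is $t_2\in(t_1,\beta]$ with $Q(t_2,c)>0$: take $t_2=\beta$ if $\kappa(\beta)<c$, and an upward crossing otherwise.

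So $Q(\cdot,c)$ has signs $-,+,-,+$ at the points $-1/c<t_0<t_1<t_2$. This is impossible for a polynomial of degree at most two, and the claim follows.

The inequality $\kappa(0)\le\kappa(\beta)$ is (2.3). Finally,
$$
\Big(\frac{\alpha+t}{1+t\kappa}\Big)'=\frac{1-\alpha\kappa-t(\alpha+t)\kappa'}{(1+t\kappa)^2}<0. \qquad ∎
$$

### Choice of the leaf

We use (2.1) twice.

* With parameters $(s,\alpha)$, on $[0,\beta]$, we call the data $h_+,f_+,P_+,W$.
* With parameters $(-s,\beta)$, on $[0,\alpha]$, we call them $h_-,f_-,P_-,Z$.

By Lemma 2,
$$
2(1+s)\beta<h_+<(m+s)\beta,\qquad 2(1-s)\alpha<h_-<(m-s)\alpha. \tag{2.4}
$$
Hence $h_+-h_--2m(\beta-\alpha)$ is negative for $\alpha$ near $0$ and positive for $\alpha$ near $1$. **From now on we fix $\alpha$ such that**
$$
h_+-h_-=2\tau=2m(\beta-\alpha), \tag{2.5}
$$
and we put $\epsilon=\alpha/\beta$.

The two problems now have the same constant $A=h_+-\tau=h_-+\tau=\frac12(h_++h_-)$. From here on, $a=A-s\beta$ denotes the constant of the first problem. The corresponding constant of the second is $A+s\alpha=a+s$. By (2.4), $a>1-s\alpha>0$, so Lemma 3 applies to both problems:
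$$
(\alpha+t)W\ \text{ and }\ (\beta+t)Z\ \text{ are positive and decreasing.} \tag{2.6}
$$
In particular $W$ and $Z$ are decreasing, and
$$
(\alpha+t)W\le\alpha,\qquad (\beta+t)Z\ge\beta z_0,\qquad\text{where } z_0:=\frac{a+s}{m\beta}\in(0,1]. \tag{2.7}
$$

For $z\in[0,1]$ define
$$
K(z)=2+s(1-z)+\tfrac18s^2(1+z)^2 .
$$
This function is decreasing in $z$ and is at most $\frac{25}8$. The next lemma is where the dimension enters.

**Lemma 4.** *Under the hypotheses of Theorem 1, we have $\frac12<\epsilon<2$ and*
$$
\epsilon+K(0)<m-2,\qquad \epsilon^{-1}+K(z_0)<m-2. \tag{2.8}
$$

*Proof. Upper bound for $\epsilon$.* By (2.4) and (2.5), $2m(\beta-\alpha)>2(1+s)\beta-(m-s)\alpha$. That is,
$$
\epsilon<\frac{2(m-1-s)}{m+s}<2. \tag{2.9}
$$

*Lower bound for $\epsilon$.* Put $\vartheta=\tau+2\alpha=m-2(m-1)\alpha$. From $h_->2(1-s)\alpha$ and (2.5) we get
$$
h_++2(1+s)\alpha>2\vartheta,\qquad a>\vartheta-s(1+\alpha). \tag{2.10}
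$$
So whenever $\vartheta>s(1+\alpha)$, inequality (2.3) gives
$$
\vartheta\,\big(\vartheta-s(1+\alpha)\big)<(1+s)m\alpha .
$$

* If $m\ge7$ and $\alpha\le\frac13$, then $\vartheta\ge\frac{m+2}3$. We obtain $\frac{m^2-4}9<\frac{2m}3$, which is false. So $\epsilon>\frac12$.
* If $m=6$, $s\le\frac12$ and $\alpha\le\frac38$, then $\vartheta\ge\frac94$. We obtain $\frac{225}{64}<\frac{216}{64}$, which is false. So $\epsilon>\frac35$.

For $m\ge8$, both parts of (2.8) now follow from $2+\frac{25}8<6$.

*First inequality for $m=6,7$.* For $m=7$, (2.9) gives $\epsilon+K(0)<\frac{12}7+\frac{25}8<5$. For $m=6$ it gives
$$
\epsilon+K(0)<\frac{10-2s}{6+s}+2+s+\frac{s^2}8\le\frac{18}{13}+\frac{81}{32}<4,
$$
because the middle expression increases with $s$.

*Second inequality for $m=6,7$.* If $\epsilon\ge1$, it follows from the first. Let $\epsilon<1$. By (2.10),
$$
z_0>1-\epsilon+\frac{(2-s)\epsilon}m .
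$$
For $m=7$ this gives $z_0>1-\frac67\epsilon$, and so
$$
\epsilon^{-1}+K(z_0)\le\epsilon^{-1}+2+\tfrac67\epsilon+\tfrac12\le\tfrac{69}{14}<5 .
$$
For $m=6$ it gives $z_0>1-\frac34\epsilon$, and so
$$
\epsilon^{-1}+K(z_0)\le\epsilon^{-1}+2+\tfrac38\epsilon+\tfrac1{32}\big(2-\tfrac34\epsilon\big)^2\le\tfrac53+2+\tfrac9{40}+\tfrac{961}{12800}<4 .
$$
In both lines the function of $\epsilon$ is decreasing on $(0,1)$. We evaluated it at $\frac12$ and at $\frac35$ respectively. ∎

## 3. The cone

Let $p=|x'|^2$, $q=|x''|^2$, $R^2=p+q+y^2$ and $\Xi=\beta p-\alpha q$. On functions of $(p,q,y)$, the operator $L=y^{2s-1}\operatorname{div}(y^{1-2s}\nabla\,\cdot\,)$ is
$$
L=4p\,\partial_p^2+2m\,\partial_p+4q\,\partial_q^2+2m\,\partial_q+\partial_y^2+\frac{1-2s}y\,\partial_y. \tag{3.1}
$$

### Coordinates

Define $\mu,\nu\ge0$ by
$$
\mu\nu=\frac{\alpha\beta y^2}{R^2},\qquad \mu-\nu=\frac{\Xi+(\beta-\alpha)y^2}{R^2}. \tag{3.2}
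$$
Then
$$
p=\frac{R^2}\alpha(\alpha+\mu)(\alpha-\nu),\qquad q=\frac{R^2}\beta(\beta-\mu)(\beta+\nu), \tag{3.3}
$$
so $\mu\in[0,\beta]$ and $\nu\in[0,\alpha]$. Both are analytic in $(p,q,y^2)$ off the cone $\{\Xi=0,\ y=0\}$. On $\{y=0\}$ we have $\mu=\Xi_+/R^2$ and $\nu=\Xi_-/R^2$, where $\Xi_\pm$ are the positive and negative parts of $\Xi$.

Differentiating (3.2) gives
$$
\begin{aligned}
R^2(\mu+\nu)\,(\partial_p,\partial_q,\partial_{y^2})\,\mu&=\big(\mu(\beta-\mu),\ -\mu(\alpha+\mu),\ P_+(\mu)\big),\\
R^2(\mu+\nu)\,(\partial_p,\partial_q,\partial_{y^2})\,\nu&=\big(-\nu(\beta+\nu),\ \nu(\alpha-\nu),\ P_-(\nu)\big).
\end{aligned} \tag{3.4}
$$
Hence $(R,\mu,\nu)$ are orthogonal coordinates on the octant of $(|x'|,|x''|,y)$, with
$$
|\nabla\mu|^2=\frac{4\mu P_+(\mu)}{R^2(\mu+\nu)},\qquad |\nabla\nu|^2=\frac{4\nu P_-(\nu)}{R^2(\mu+\nu)} .
$$
The operator $L$ is the Laplacian of this octant with weight $(pq)^{(m-1)/2}y^{1-2s}$. That weight is a constant times $R^{2m-1-2s}(P_+P_-)^{(m-1)/2}(\mu\nu)^{1/2-s}$. Therefore
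$$
L=\partial_R^2+\frac{2m+1-2s}R\,\partial_R+\frac{4\,(S_++S_-)}{R^2(\mu+\nu)},\qquad
S_\pm=P_\pm\big(t\partial_t^2+(1-s)\partial_t\big)+\frac m2\,tP_\pm'\,\partial_t ,
$$
where $S_+$ acts in $t=\mu$ and $S_-$ acts in $t=\nu$.

### Definition and basic properties

Set
$$
U=(4\alpha\beta)^{-s/2}\,R^s\,\mu^sf_+(\mu)\,f_-(\nu). \tag{3.5}
$$
By (2.1) and (2.5),
$$
S_+(t^sf_+)=\tfrac s4\big(-h_--(2m-s)t\big)\,t^sf_+,\qquad S_-f_-=\tfrac s4\big(h_--(2m-s)t\big)f_- .
$$
The radial part of $L$ contributes $s(2m-s)U/R^2$. Hence $LU=0$ in $\{y>0\}$, where $U$ is smooth and positive.

Near points with $y=0$ and $\Xi>0$, the function $U$ is smooth in $(p,q,y^2)$. Near points with $y=0$ and $\Xi<0$, it is $y^{2s}$ times such a function, because $\mu=\alpha\beta y^2/(R^2\nu)$. With $\xi=\Xi/(2\sqrt{\alpha\beta}\,R)$, we find on $\{y=0\}$:
$$
U=\xi_+^s\,f_+(\mu),\qquad \lim_{y\downarrow0}y^{1-2s}U_y=2s\,(4|\xi|)^{-s}f_-(\nu)\,\mathbf 1_{\{\xi<0\}}\quad(\xi\ne0). \tag{3.6}
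$$
For comparison, $H$ has trace $\xi_+^s$ and flux $j_H(\xi)=2s(4|\xi|)^{-s}\mathbf 1_{\{\xi<0\}}$.

Let $\varrho=|\Xi|+y$. When $R$ stays in a compact subset of $(0,\infty)$, $\varrho$ is comparable to $\mu+\nu$. Then (3.2) and (3.4) give
$$
|U_p|+|U_q|\le C\varrho^{s-1},\qquad y^{1-2s}|U_y|\le C\frac{\nu^{1-s}}{\mu+\nu}\le C\varrho^{-s}. \tag{3.7}
$$
The resulting bound for $y^{1-2s}|\nabla U|^2$ is homogeneous of degree $-1$ in $(\Xi,y)$ and is locally integrable. By homogeneity, $U$ also has finite energy near the origin.

### The Hessian estimate

Let $T=\alpha\partial_p+\beta\partial_q$, so that $T\Xi=0$.

**Proposition 5.** *In $\{y>0\}$ we have $U_p>0>U_q$, and*
$$
-\frac{4q}\beta\,T\log U_p\le K(z_0),\qquad -\frac{4p}\alpha\,T\log(-U_q)\le K(0).
$$

*Proof.* We have $\mu\partial_\mu\log U=\frac s2(1+W)$ and $\nu\partial_\nu\log U=\frac s2(1-Z)$, where $W=W(\mu)$ and $Z=Z(\nu)$. So (3.4) gives
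$$
U_p=\frac{sU\,N_1}{2R^2(\mu+\nu)},\qquad -U_q=\frac{sU\,N_2}{2R^2(\mu+\nu)},
$$
where
$$
N_1=(\beta-\mu)W+(\beta+\nu)Z,\qquad N_2=(\alpha+\mu)W+(\alpha-\nu)Z .
$$
By (2.6), each $N_i$ is positive and is decreasing in $\mu$ and in $\nu$.

Again by (3.4),
$$
TR^2=1,\qquad R^2\,T\mu=-\frac{\mu^2}{\mu+\nu},\qquad R^2\,T\nu=-\frac{\nu^2}{\mu+\nu}.
$$
Hence $TN_i\ge0$, and
$$
R^2\,T\log U=\frac s2\,\frac{\nu Z-\mu W}{\mu+\nu},\qquad R^2\,T\log\big(R^2(\mu+\nu)\big)=\frac{2\mu\nu}{(\mu+\nu)^2}.
$$
Thus, for both $G=U_p$ and $G=-U_q$,
$$
-R^2\,T\log G\le\frac{2\mu\nu}{(\mu+\nu)^2}+\frac s2\,\frac{\mu W-\nu Z}{\mu+\nu}. \tag{3.8}
$$

For $G=U_p$, multiply (3.8) by $4q/(\beta R^2)=4(\beta-\mu)(\beta+\nu)/\beta^2$, and put
$$
\theta=\frac{\mu(\beta+\nu)}{\beta(\mu+\nu)},\qquad\text{so that}\qquad 1-\theta=\frac{\nu(\beta-\mu)}{\beta(\mu+\nu)} .
$$
Using (2.7), the right side becomes
$$
8\theta(1-\theta)+2s\theta\,\frac{(\beta-\mu)W}\beta-2s(1-\theta)\frac{(\beta+\nu)Z}\beta\le8\theta(1-\theta)+2s\theta-2s(1-\theta)z_0 .
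$$
The maximum of the last expression over $\theta\in\mathbb R$ is $K(z_0)$.

For $G=-U_q$, multiply (3.8) by $4p/(\alpha R^2)=4(\alpha+\mu)(\alpha-\nu)/\alpha^2$, and put $\theta=\frac{\mu(\alpha-\nu)}{\alpha(\mu+\nu)}$. Drop the term containing $Z$ and use $(\alpha+\mu)W\le\alpha$. The result is at most $8\theta(1-\theta)+2s\theta\le K(0)$. ∎

## 4. Barriers

Let $e>0$. The formula
$$
q=\omega^{-\frac{2e}{1+2e}}\,(\omega+1+2e)^{-\frac{2+2e}{1+2e}}
$$
defines a decreasing diffeomorphism $\omega\mapsto q$ of $(0,\infty)$, with
$$
\frac{dq}q=-\frac{2(\omega+e)}{\omega(\omega+1+2e)}\,d\omega .
$$
Define $\varphi^e(q)=q\,\omega(\omega+2e)$. Differentiating shows that $\varphi=\varphi^e$ satisfies
$$
\varphi'=-\omega<0,\qquad \varphi=q\omega^2+2eq\omega,\qquad 2q\varphi''=\omega\,\frac{\omega+1+2e}{\omega+e}\le\Big(2+\frac1e\Big)\omega. \tag{4.1}
$$
Also $\varphi(0+)=1$, so $0<\varphi\le1$. Since $q\omega^2\le1$, the function $x''\mapsto\varphi(|x''|^2)$ is Lipschitz.

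For $\lambda>0$, the rescaled function $\varphi^e_\lambda(q)=\lambda\varphi^e(q/\lambda)$ also satisfies (4.1), with $\omega=-(\varphi_\lambda^e)'$. Moreover $0<\partial_\lambda\varphi^e_\lambda\le1+\frac1{2e}$.

Define
$$
\overline v_\lambda=U\big(p+\varphi_\lambda^{\epsilon}(q),\,q,\,y\big),\qquad \underline v_\lambda=U\big(p,\,q+\varphi_\lambda^{1/\epsilon}(p),\,y\big).
$$
By Proposition 5, $\underline v_\lambda\le U\le\overline v_\lambda$. The family $\overline v_\lambda$ increases with $\lambda$ and the family $\underline v_\lambda$ decreases. Both tend to $U$ locally uniformly as $\lambda\to0$.

Write $v_\lambda$ for either family. Then $v_\lambda(X)=\lambda^{s/2}v_1(X/\sqrt\lambda)$. Near the origin, $\overline v_1$ is positive and $\underline v_1$ is $y^{2s}$ times a Lipschitz function. So on any fixed ball,
$$
\overline v_\lambda\to\infty\ \text{ uniformly}\qquad\text{and}\qquad J(\underline v_\lambda)\to0\qquad\text{as }\lambda\to\infty. \tag{4.2}
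$$

**Lemma 6.** *In $\{y>0,\ pq>0\}$ we have $L\overline v_\lambda\le0\le L\underline v_\lambda$.*

*Proof.* Let $\varphi=\varphi_\lambda^\epsilon$, and evaluate the derivatives of $U$ at $(p+\varphi,q,y)$. Apply (3.1) and subtract the equation $LU=0$ at that point:
$$
L\overline v_\lambda=4(q\omega^2-\varphi)U_{pp}-8q\omega\,U_{pq}+(4q\varphi''-2m\omega)U_p .
$$
By (4.1), the first two terms sum to $-8q\omega(\epsilon U_{pp}+U_{pq})=-8\omega\frac q\beta TU_p$. Proposition 5, (4.1) and Lemma 4 now give
$$
L\overline v_\lambda\le2\omega\,U_p\,\big[K(z_0)+2+\epsilon^{-1}-m\big]\le0 .
$$
Exchanging the roles of $p$ and $q$, the same computation gives
$$
-L\underline v_\lambda\le2\omega\,(-U_q)\,\big[K(0)+2+\epsilon-m\big]\le0. \qquad ∎
$$

### The free boundaries of the barriers

Let $\Xi_\lambda(x)$ and $R_\lambda(x)$ be the values of $\Xi$ and $R$ at the shifted point, with $y=0$. The free boundary of $v_\lambda$ is $\Gamma_\lambda=\{\Xi_\lambda=0\}\subset\mathbb R^n$.

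For the upper family, $\Xi_\lambda=\beta(p+\varphi)-\alpha q$. This is positive on $\{q=0\}$ and smooth elsewhere. By (4.1),
$$
|\nabla_x\Xi_\lambda|^2=4\beta^2p+4q(\alpha+\beta\omega)^2=4\beta^2(p+\varphi)+4\alpha^2q .
$$
On $\Gamma_\lambda$ this equals $4\alpha\beta R_\lambda^2>0$. The same conclusion holds for the lower family, by symmetry.

Thus $\Gamma_\lambda$ is a smooth hypersurface. Let $d_\lambda$ be the signed distance to it, positive where $\Xi_\lambda>0$. Then $\Xi_\lambda/(2\sqrt{\alpha\beta}R_\lambda)=d_\lambda(1+O(|d_\lambda|))$. So (3.6) gives
$$
v_\lambda(x,0)=(d_\lambda)_+^s\,\big(1+O(|d_\lambda|)\big),\qquad j_\lambda:=\lim_{y\downarrow0}y^{1-2s}\partial_yv_\lambda=j_H(d_\lambda)\,\big(1+O(|d_\lambda|)\big), \tag{4.3}
$$
with $j_\lambda\ge0$.

Here and below, estimates are uniform for bounded $X$ and for $\lambda$ in a compact interval $I\subset(0,\infty)$. In this range the shifted point stays away from the origin, so (3.7) applies with $\varrho$ comparable to $|d_\lambda|+y$. Hence $v_\lambda$ has locally finite energy, and
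$$
|\Xi_\lambda|\asymp|d_\lambda|,\qquad |\partial_\lambda\Xi_\lambda|\le C,\qquad |\partial_\lambda v_\lambda|\le C(|d_\lambda|+y)^{s-1}. \tag{4.4}
$$

Write $D(u,\phi)=\int_{\{y>0\}}y^{1-2s}\nabla u\cdot\nabla\phi$ and $D(\phi)=D(\phi,\phi)$. Call $\phi$ *admissible* if it is nonnegative, bounded, of finite energy, and compactly supported in $\{y\ge0\}$. For admissible $\phi$,
$$
D(\overline v_\lambda,\phi)\ge-\int_{\mathbb R^n}j_\lambda\,\phi(x,0)\,dx,\qquad D(\underline v_\lambda,\phi)\le0. \tag{4.5}
$$

To prove this for smooth $\phi$, integrate by parts on $\{y>y_0\}$ and use Lemma 6. The subspaces $\{x'=0\}$ and $\{x''=0\}$ contribute nothing, since they have codimension $m\ge2$ and $v_\lambda$ is locally Lipschitz in $\{y>0\}$. Then let $y_0\to0$. By (3.7), the flux is dominated by the locally integrable function $C|d_\lambda|^{-s}$. The general case follows by approximating $\phi$ with uniformly bounded, nonnegative smooth functions.

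## 5. Minimality

We first record what the minimality of $H$ says. Let $D_1$ denote the form $D$ for $n=1$, and let $\psi(\xi,y)$ be admissible. Integration by parts gives $D_1(H,\psi)=-\int j_H\,\psi(\xi,0)\,d\xi$. Comparing $H$ with $H+\psi$ yields
$$
D_1(\psi)-2\int j_H\,\psi(\xi,0)\,d\xi\ge-\Lambda\,|\{\xi<0:\psi(\xi,0)>0\}|. \tag{5.1}
$$
If $\psi(\xi,0)=0$ for $\xi<0$, comparing $H$ with $(H-\psi)_+$ yields
$$
D_1(\psi)\ge\Lambda\,|\{\xi>0:\psi(\xi,0)\ge\xi^s\}|. \tag{5.2}
$$

**Lemma 7.** *Fix a ball $B$, a compact interval $I\subset(0,\infty)$ and one of the two families $v_\lambda$. There is a constant $C$, and for each small $\delta>0$ there are $C_\delta,\eta_\delta>0$, with the following property. Let $\lambda,\lambda+\eta\in I$ with $0<\eta<\eta_\delta$. Let $g$ lie between $v_\lambda$ and $v_{\lambda+\eta}$ in $B$, with $g=v_\lambda$ near $\partial B$. Then*
$$
J(g)\ge J(v_\lambda)-C\delta\eta-C_\delta\eta^2 .
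$$

*Proof.* Write $v,d,\Gamma,j$ for $v_\lambda,d_\lambda,\Gamma_\lambda,j_\lambda$. The function $\phi=|g-v|$, extended by zero, is admissible. Let $E\subset\mathbb R^n$ be the set where exactly one of $g(\cdot,0)$ and $v(\cdot,0)$ is positive. By (4.4), if $\eta_\delta$ is small then
$$
E\subset\{|d|\le C\eta\}\subset\{|d|<\delta\},\qquad \phi\le C_\delta\eta\ \text{ on }\{|d|+y\ge\delta\}.
$$

Choose a Lipschitz cutoff $0\le\chi\le1$ that equals $1$ on $\{|d|+y\le\delta\}$ and $0$ on $\{|d|+y\ge2\delta\}$. Then
$$
D(\chi\phi)\le(1+\delta)D(\phi)+C_\delta\eta^2 .
$$
Use normal coordinates $x=\zeta+\xi\,\mathbf n(\zeta)$, with $\zeta\in\Gamma$ and $\xi=d$. On the support of $\chi\phi$ their Jacobian is $1+O(\delta)$. Let $\psi_\zeta(\xi,y)$ and $E_\zeta$ be the slices of $\chi\phi$ and $E$. For almost every $\zeta$ the slice $\psi_\zeta$ is admissible, and $\int_\Gamma|E_\zeta|\,d\zeta\le C\eta$.

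Put $b=1-C_0\delta$, where $C_0$ is large and independent of $\delta$. Discarding the derivatives tangent to $\Gamma$, we get
$$
D(\phi)\ge b\int_\Gamma D_1(\psi_\zeta)\,d\zeta-C_\delta\eta^2. \tag{5.3}
$$

*Upper family.* Here $g=v+\phi$, and $E=\{d<0,\ \phi(\cdot,0)>0\}$ up to a null set. By (4.5), (4.3) and (5.3),
$$
\begin{aligned}
J(g)-J(v)&\ge D(\phi)-2\int_Ej\phi+\Lambda|E|\\
&\ge\int_\Gamma\Big[bD_1(\psi_\zeta)-\frac2b\int j_H\,\psi_\zeta(\xi,0)\,d\xi+b\Lambda|E_\zeta|\Big]d\zeta-C_\delta\eta^2 .
\end{aligned}
$$
By (5.1) applied to $b^2\psi_\zeta$, the bracket is at least $(b-b^{-3})\Lambda|E_\zeta|\ge-C\delta|E_\zeta|$.

*Lower family.* Here $g=v-\phi$, and the trace of $\phi$ vanishes on $\{d<0\}$. On $E$ we have $\phi=v\ge b\,d^s$, by (4.3). So (5.2) applied to $\psi_\zeta/b$ gives $D_1(\psi_\zeta)\ge b^2\Lambda|E_\zeta|$. By (4.5) and (5.3),
$$
J(g)-J(v)\ge D(\phi)-\Lambda|E|\ge(b^3-b^{-1})\Lambda\int_\Gamma|E_\zeta|\,d\zeta-C_\delta\eta^2 .
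$$

In both cases the claim follows from $\int_\Gamma|E_\zeta|\,d\zeta\le C\eta$. ∎

**Proof of Theorem 1.** By (3.5) and (3.6), $U$ has the stated homogeneity, symmetry and positivity set. It remains to prove that it minimizes.

Let $u\ge0$ equal $U$ near $\partial B$. Truncating $u$ at $\max_{\overline B}U$ does not increase $J$, so we may assume that $u$ is bounded. Write $\wedge$ and $\vee$ for minimum and maximum. We use the identity
$$
J(u_1\wedge u_2)+J(u_1\vee u_2)=J(u_1)+J(u_2). \tag{5.4}
$$

The function $g=\overline v_\lambda\vee(u\wedge\overline v_{\lambda+\eta})$ satisfies the hypotheses of Lemma 7, because $u=U\le\overline v_\lambda$ near $\partial B$. By (5.4),
$$
J(u\wedge\overline v_{\lambda+\eta})-J(u\wedge\overline v_\lambda)=J(g)-J(\overline v_\lambda)\ge-C\delta\eta-C_\delta\eta^2 .
$$
Sum this over a uniform partition of $I$. Let the mesh tend to zero, and then let $\delta\to0$. Since $I$ is arbitrary, $\lambda\mapsto J(u\wedge\overline v_\lambda)$ is nondecreasing on $(0,\infty)$. By (4.2), it equals $J(u)$ for large $\lambda$.

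As $\lambda\to0$, the functions $u\wedge\overline v_\lambda$ converge uniformly to $u\wedge U$, with bounded energy. Both terms of $J$ are lower semicontinuous under this convergence. Therefore
$$
J(u\wedge U)\le J(u).
$$

In the same way, Lemma 7 with $g=\underline v_\lambda\wedge(u\vee\underline v_{\lambda+\eta})$ shows that $\lambda\mapsto J(u\vee\underline v_\lambda)$ is nondecreasing. By (5.4) and (4.2),
$$
J(u\vee\underline v_\lambda)\le J(u)+J(\underline v_\lambda)\to J(u)\qquad\text{as }\lambda\to\infty .
$$
So $J(u\vee\underline v_\lambda)\le J(u)$ for every $\lambda$. Letting $\lambda\to0$ gives
$$
J(u\vee U)\le J(u).
$$

Adding the two inequalities and using (5.4), we obtain $J(u)+J(U)\le2J(u)$. Hence $J(U)\le J(u)$. ∎
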